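\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\lambda}\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{bem}[thm]{Remark}
\newtheorem{bsp}[thm]{Example}

\begin{document}
\title{Extended states for weak random perturbations\\ of the lattice Laplacian\\ with arbitrary bounded coupling constants}
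\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a delocalization theorem for the Anderson model $H_\omega=H_0+\la V_\omega$ on $\ZZ^d$, $d\ge3$. The coupling constants are independent with an arbitrary common distribution of bounded support, so the Bernoulli case is included. For small $\la$ the operator has almost surely absolutely continuous spectrum, and its essential support covers the band $[-2d,2d]$ up to a set whose measure tends to zero with $\la$. If the distribution has a bounded density, the spectrum is purely absolutely continuous on any prescribed compact set of interior band energies which avoids the band centre.
\end{abstract}

\section{Introduction and results}\label{s1}

\subsection*{Extended states}
The physical picture that grew out of Anderson's paper \cite{An} has two halves. Disorder should localize the states near the edges of a spectral band. In dimension three or more, weak disorder should leave the states inside the band extended. Neither statement should depend on the distribution of the disorder.

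For the first half this independence was reached step by step. Veseli\'c \cite{Ve} proved localization at internal band edges with regular Floquet eigenvalues, without the earlier decay conditions on the density of the coupling constants. The regularity hypothesis was later removed \cite{ST}, and also shown to be generic \cite{TY}. Bernoulli variables required new methods \cite{BK,DS,LZ,LLZ}.

The second half is the first problem in Simon's list \cite{Si}. A recent preprint of OpenAI \cite{OA} treats it for the uniform distribution, in a small energy window. That proof reveals the binary digits of the coupling constants one after another and ends with spectral averaging. Neither device is available for a Bernoulli variable. In Theorem \ref{main} we obtain extended states for every bounded distribution, and throughout the band.

Below we define the model and state the theorem and the technical Proposition \ref{tech} behind it. Section \ref{s2} derives the former from the latter and discusses related work. Section \ref{s3} sets up an induction, Sections \ref{s4} to \ref{s6} carry out the induction step, and Section \ref{s7} completes the proof. The proofs of two lemmas are deferred to an appendix.

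\subsection*{The model}
Let $d\ge3$. On $\ell^2(\ZZ^d)$ consider
\[
(H_\omega\psi)(x)=(H_0\psi)(x)+\la\omega_x\psi(x),\qquad (H_0\psi)(x)=-\sum_{\|y-x\|_1=1}\psi(y).
\]
The coupling constants $\omega_x$ are independent with common distribution $\mu$. We assume only that $\mu$ has bounded support and is not a point mass. After an affine change, $\mu$ has mean $0$ and variance $1$. For $\im z>0$ put
\[
m_\omega(z)=\langle\delta_0,(H_\omega-z)^{-1}\delta_0\rangle,\qquad m_0(z)=\langle\delta_0,(H_0-z)^{-1}\delta_0\rangle .
\]
The function $m_0$ extends continuously to $\RR$, and $\im m_0>0$ on $]-2d,2d[$. Fix a compact set
\[
I\subset\ ]-2d,2d[\ \setminus\{0\}.
\]
Positive constants $c,C$ depend only on $d,\mu,I$ and may change from line to line. We write $|x|$ for the maximum norm and $\langle x\rangle=1+|x|$.

\subsection*{Results}
\begin{thm}\label{main}
There are $c,\la_0>0$ such that for every $\la\in\,]0,\la_0[$ there is a Borel set $I_\la\subset I$ with $|I\setminus I_\la|\le\la$ and the following properties.
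\begin{enumerate}
\item[(a)] $\EE\min\{1,|m_\omega(E+i0)-m_0(E)|\}\le\la^c$ for almost every $E\in I_\la$.
\item[(b)] Almost surely $H_\omega$ has absolutely continuous spectrum, and $I_\la$ is contained in its essential support.
\item[(c)] If $\mu$ is H\"older continuous, then $I_\la=I$. If $\mu$ has a bounded density, then the spectrum in $I$ is almost surely purely absolutely continuous.
\end{enumerate}
\end{thm}

The theorem rests on an estimate for a random cube in an absorbing medium, which is uniform in the size of the cube.

\begin{prp}\label{tech}
There are $c,\la_0>0$ and, for $\la<\la_0$, sets $I_\la\subset I$ with $|I\setminus I_\la|\le\la$, and $I_\la=I$ for H\"older continuous $\mu$, such that the following holds. Let $E\in I_\la$, $E_*\in I$, $|E-E_*|\le\la$, and let $\Lambda$ be a cube centred at $0$. Then the operator
$H^\Lambda=H_0+\la\omega\chi_\Lambda-\la^2m_0(E_*)\chi_{\Lambda^c}$ satisfies
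\[
\PP\big\{|\langle\delta_0,(H^\Lambda-E)^{-1}\delta_0\rangle-m_0(E)|>\la^c\big\}\le\la .
\]
\end{prp}

\begin{bem}
For singular $\mu$ we do not exclude singular spectrum in $I$. We do not treat the band centre, periodic background potentials, or the continuum operators of \cite{Ve}.
\end{bem}

\begin{bsp}
Let $\omega_x=\pm1$ with probability $1/2$ each. For small $\la$ the spectrum is $[-2d-\la,2d+\la]$. Exhausting the band by sets $I$, we see that the part of this interval outside the essential support of the absolutely continuous spectrum has measure $o(1)$ as $\la\to0$.
\end{bsp}

At any fixed $\la>0$ there is an interval at the bottom of the spectrum in which the spectrum is pure point with exponentially decaying eigenfunctions. This is proved in \cite{EK} for H\"older continuous $\mu$, and in \cite{LZ} for the example above with $d=3$; see \cite{LLZ} for higher dimensions. Hence:

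\begin{kor}
For weak disorder, the Anderson--Bernoulli model on $\ZZ^3$ has almost surely both an interval of localized states and absolutely continuous spectrum. The same holds for all $d\ge3$ if $\mu$ is H\"older continuous.
\end{kor}

\section{Artificial damping and related ideas}\label{s2}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $E_*$ and put $m^\Lambda(z)=\langle\delta_0,(H^\Lambda-z)^{-1}\delta_0\rangle$. This is a Herglotz function, and $m^\Lambda(z)\to m_\omega(z)$ for $\im z>0$ as $\Lambda\nearrow\ZZ^d$. Let $\Psi(m)=(m-i)/(m+i)$. The functions $\Psi(m^\Lambda)$ are analytic and bounded by one, so their boundary values converge to those of $\Psi(m_\omega)$ in the weak-$*$ topology of $L^\infty(\RR)$. Let $S\subset I_\la\cap[E_*-\la,E_*+\la]$ be a Borel set. Lower semicontinuity, Fatou's lemma and Proposition \ref{tech} give
\[
\EE\int_S|\Psi(m_\omega)-\Psi(m_0)|\,dE\le\liminf_\Lambda\,\EE\int_S|\Psi(m^\Lambda)-\Psi(m_0)|\,dE\le C(\la^c+\la)|S|.
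\]
Since $S$ is arbitrary and finitely many $E_*$ suffice, (a) follows with a smaller $c$.

For almost every $E\in I_\la$, part (a) shows that $0<\im m_\omega(E+i0)<\infty$ with positive probability. The event that this holds with $\delta_0$ replaced by some $\delta_x$ is translation invariant, so it has probability one. Fubini's theorem gives (b).

Let $\mu$ have a bounded density. Jak\v si\'c and Last \cite{JL} proved that then the spectral measures of $\delta_x$ and $\delta_y$ are almost surely equivalent, provided their cyclic subspaces are not orthogonal. This holds because $\langle\delta_x,H_\omega^{k}\delta_y\rangle\ne0$ for $k=\|x-y\|_1$. So almost surely the set of $E\in I$ at which $0<\im m_\omega(E+i0)<\infty$ fails is a null set. By the rank one formula it does not depend on $\omega_0$. It carries the singular part in $I$ of the spectral measure of $\delta_0$, and by spectral averaging over $\omega_0$ \cite{SW} its mass is almost surely zero. The same applies to every $\delta_x$. (For this way of obtaining purity see also \cite{JL2}.)
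\end{proof}

Before \cite{OA}, extended states were known on trees \cite{Kl}, and dynamical delocalization for random Landau Hamiltonians \cite{GKS}. On $\ZZ^d$ diffusion had been established up to times depending on $\la$ \cite{ESY,BDH}.

Our proof uses no theorem of \cite{OA}, but it owes its basic strategy to that paper. There an artificial damping is gradually exchanged for true randomness, in random order. Three quantities are followed: the entrywise square of the resolvent, the fourth moments of its rows, and a Dirichlet form supplied by the Ward identity. We also take from \cite{OA} the comparison form $W$ below, the use of regularized weights to decide which sites to reveal near a failure, and the counting of failures by witnesses.

Here each coupling constant is revealed in one piece. An unrevealed site carries the complex potential of the coherent potential approximation \cite{So}. Revealing a site then acts on the Dirichlet form, on average, as the elimination of a node from a resistor network. We sum the errors as in the approximate Gaussian elimination of Kyng and Sachdeva \cite{KS}. Transience for $d\ge3$ makes them small.

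The price is that the damped sites become sparse, while in \cite{OA} half of all sites stay damped. This calls for three new arguments. The sites which remain damped must be selected (Lemma \ref{select}). The resolvent must be shown to stay short ranged although most sites are undamped (Proposition \ref{local}). Finally, where the random values are unfavourable we use substitute values, and restore the true ones much later by a deterministic argument (Section \ref{s6}).

\section{States}\label{s3}

From now on $E,E_*,\Lambda$ are fixed and $\la$ is sufficiently small. No constant depends on $\Lambda$.

\subsection*{Identities}
Put $\sigma^0=-\la^2m_0(E_*)$. A \emph{state} consists of a set $A\subset\Lambda$ of \emph{active} sites and a potential $\sigma:\ZZ^d\to\CC$ with
\[
\sigma=\sigma^0\text{ on }\Lambda^c,\qquad |\sigma-\sigma^0|\le\tfrac12|\im\sigma^0|\text{ on }A,\qquad \sigma_x\in\la\supp\mu\text{ on }\Lambda\setminus A .
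\]
The sites of $O=A\cup\Lambda^c$ are \emph{open}, the others \emph{closed}. Thus $\gamma=-\im\sigma$ is comparable to $\la^2$ on $O$ and vanishes elsewhere. The \emph{free state} has $A=\Lambda$ and $\sigma\equiv\sigma^0$. Its resolvent is denoted by $G^0$.

The resolvent $G=(H_0+\sigma-E)^{-1}$ always exists. Indeed, we invert a finite rank perturbation of an invertible operator. A vector in its kernel vanishes on $O$, and $H_0+\sigma$ has no finitely supported eigenvector. The matrix $G$ is symmetric. Put $g_x=G_{xx}$, and $s=\gamma^{1/2}G\gamma^{1/2}$ on $\ell^2(O)$. The Ward identity $\im G=G\gamma G^*=G^*\gamma G$ gives
\begin{equation}\label{ward}
\|s\|\le1,\qquad\|G_{OO}\|\le C\la^{-2},\qquad\|G_{\cdot\,O}\|^2\le C\la^{-2}\|G\| .
\end{equation}
If $\sigma$ is changed to $\sigma+h$, the new resolvent is
\begin{equation}\label{res}
G'=G-GTG,\qquad T=h(1+Gh)^{-1}=h-hG'h .
\end{equation}

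A state is \emph{tame} on $\cA\subset A$ if $|G_{xy}-G^0_{xy}|\le c_0$ for $x,y\in\cA$, where $c_0$ is a small constant. By Lemma \ref{free} below, $|g_x|\asymp\im g_x\asymp1$ on $\cA$. The Ward identity and interpolation then give, for $x\in\cA$,
\begin{gather}
\|G_{x\cdot}\|_{\ell^2(O)}\le C\la^{-1},\qquad\|G\|_{\ell^2(O)\to\ell^4(\cA)}\le C\la^{-3/2},\label{rows}\\
\nu_x:=\sum_{y\in O\setminus x}|s_{xy}|^2=\gamma_x\im g_x-\gamma_x^2|g_x|^2\asymp\la^2 .\label{nu}
\end{gather}
To \emph{close} $z\in\cA$ with value $v\in\la\supp\mu$ means to replace $\sigma_z$ by $v$. Then
\begin{equation}\label{close}
G'_{xy}=G_{xy}-t_zG_{xz}G_{zy},\qquad t_z=\frac{v-\sigma_z}{1+(v-\sigma_z)g_z}=O(\la).
\end{equation}
Let $\EE_v$ denote the average over $v$ with the law of $\la\omega_z$, and put
\[
e_z=\EE_vt_z,\qquad b_z=\EE_v|t_z|^2,\qquad\beta_z=\EE_vt_z^2 .
\]
Both $b_z$ and $\beta_z$ equal $\la^2(1+O(\la))$. We call $\ell_z=\la^{-2}|e_z|$ the \emph{lag}. Averaging the identity $\im t_z=\gamma_z|1-g_zt_z|^2-|t_z|^2\im g_z$ yields
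\begin{equation}\label{opt}
b_z\nu_z=\gamma_z^2(1+O(\ell_z)).
\end{equation}

We follow three quantities:
\begin{gather*}
\phi_x(\cA)=\la^{1/2}\|G_{x\cdot}\|_{\ell^4(\cA\setminus x)},\qquad K=(\la^2G_{xy}^2)_{x,y\in A},\\
D(f)=\frac12\sum_{x,y\in O}|s_{xy}|^2(f_x-f_y)^2=\frac12\|[f,s]\|_{HS}^2 .
\end{gather*}
Here $f$ is real and vanishes outside $\Lambda$. Quadratic forms are identified with their matrices. For $A'\subset A$ let $D_{A'}(f)$ be the minimum of $D$ over the values of $f$ on $A\setminus A'$. This is a Schur complement, so its inverse is the restriction of $D^{-1}$ to $A'$. We compare $D$ with
\[
W(f)=\inf_{w\in\ell^2}\big(\|f-w\|_2^2+\la^{-4}\|\nabla w\|_2^2\big),
\]
and write $W_A$ for its minimum over the values of $f$ on $\Lambda\setminus A$. The symbol of $W$ is comparable to $\min(1,\la^{-4}|p|^2)$. Moreover $W^{-1}=1+\la^4\cG$, where $0\le\cG_{xy}\le C\langle x-y\rangle^{-1}$ is the Green function of the lattice Laplacian. As $d\ge3$, the Sobolev inequality gives
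\begin{equation}\label{sob}
\|f\|_6^2\le CW(f),\qquad W^{-1}(y)\le\|y\|_2^2+C\la^4\|y\|_{6/5}^2 .
\end{equation}
From the symbol we also read off
\begin{equation}\label{shift}
\|f(\cdot+u)-f\|_2^2\le C(1+\la^4|u|^2)W(f).
\end{equation}

A state has \emph{range} $(L,M)$ if $\|e^\varphi Ge^{-\varphi}\|\le M$ for all bounded real $\varphi$ with Lipschitz constant at most $1/L$. In particular $|G_{xy}|\le Me^{-|x-y|/L}$ for all $x,y\in\ZZ^d$.

\begin{lem}\label{free}
The free state has range $(C\la^{-2},C\la^{-2})$, and
\begin{enumerate}
\item[(a)] $|G^0_{xy}|\le C\langle x-y\rangle^{-1/2}$, $|G^0_{xx}-m_0(E)|\le C\la$, $\ell_x\le C\la^{1/2}$, $\phi_x(\Lambda)\le C\la^{1/(2d+2)}$;
\item[(b)] $\|K\|\le1/10$;
\item[(c)] $D\asymp\la^2W$ and $\sum_y|G^0_{xy}|^2|x-y|\le C\la^{-4}$.
\end{enumerate}
\end{lem}
The proof is in the appendix.

\subsection*{Regular states}
A state $(A',\sigma')$ is an \emph{$(\ep,r)$-successor} of $(A,\sigma)$ if $A'\subset A$ and
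\begin{enumerate}
\item[(S1)] $|G'_{xy}-G_{xy}|\le\ep$ and $|\sigma_x'-\sigma_x|\le\la^2\ep$ for $x,y\in A'$;
\item[(S2)] $(1-r)D_{A'}\le D'\le(1+r)D_{A'}$;
\item[(S3)] $1-K'$ is the Schur complement onto $A'$ of $1-K-\cK+\cD$, where $\|\cK\|\le r$, and $\cD$ is diagonal, supported in $A\setminus A'$, with entries $O(\la)$.
\end{enumerate}
Schur complements can be iterated, and in a chain of successors the matrices $\cD$ have disjoint supports. So the errors simply accumulate.

Put $n_0=\lceil\log_2\la^{-1}\rceil$, $n_{k+1}=n_k^4$, $a=1/(20d+20)$ and $a'=a/200$. The indices $n_k\le n<n_{k+1}$ form the $k$th \emph{epoch}. For these let
\[
\ep_n=2^{-a(n-n_k)-a'n_k},\quad r_n=2^{-a''n},\quad L_n=2^{n^3},\quad M_n=2^{n^{20}n_k},\quad R_n=L_{n+2}+1 .
\]
The exponent $a''\in\,]0,a']$ is chosen last. Note that $2^{-an}\le\ep_n\le2^{-a'n}$ and $\la^{-1}\le2^n$. We write $X\lesssim Y$ for $X\le n^CY$. A quantity of size $O(2^{-2^n})$ is \emph{negligible}; an example is $M_{n+1}^Ce^{-cR_n/L_{n+1}}$.

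A state is \emph{$n$-regular} if it has range $(L_n,M_n)$, if for all $x\in A$
\begin{equation}\label{reg}
\ell_x=0,\qquad\phi_x(A)\le\ep_n,\qquad\sum_{y\in A\setminus x}|x-y|^{-d-1}\le C_02^{n_0-n},
\end{equation}
where $C_0=\sum_{y\ne0}|y|^{-d-1}$, and if it is an $(\ep_n,r_n)$-successor of an $(n-1)$-regular state (of the free state, if $n=n_0$). By Lemma \ref{free}, every such state satisfies
\begin{equation}\label{cons}
|G_{xy}-G^0_{xy}|\le C\la^{a'}\quad(x,y\in A),\qquad D\asymp\la^2W_A,\qquad\|K\|\le1/2 .
\end{equation}
For the last bound, note that $1-K$ is a Schur complement of a matrix within $1/4$ of the identity. The intermediate successors constructed below satisfy (\ref{cons}) for the same reasons.

\begin{lem}\label{range}
In (a) and (b) let a state of range $(L,M)$, $M\ge\la^{-2}$, be changed as in (\ref{res}), with $\|T\|\le Y$ and $Y\ge1$.
\begin{enumerate}
\item[(a)] If $h$ is supported on open sites, the new range is $(C\la^{-2}YL\log M,\ C\la^{-2}YM)$.
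\item[(b)] If $h$ is supported on $N$ sites, the new range is $(CNL\log(NMY),\ CM^2Y)$.
\item[(c)] Tile $\ZZ^d$ by cubes $B$ of side $R_n$, and let $jB$ be the concentric cube of side $jR_n$. Suppose a state agrees on every $5B$ with some state of range $(L,M)$, where $L\le L_{n+1}$, $M\le M_{n+1}$. Then it has range $(2L,CM)$, and the rows $x\in3B$ of the two resolvents differ negligibly.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $Q=\supp h$ and $G^\zeta=e^{\zeta\varphi}Ge^{-\zeta\varphi}$, with $\varphi$ as in the definition of range. By (\ref{ward}) and the three lines theorem, for $|\re\zeta|\le1/\log M$,
\[
\|G^\zeta_{QQ}\|\le C\la^{-2},\qquad\|G^\zeta_{\cdot\,Q}\|+\|G^\zeta_{Q\,\cdot}\|\le C\la^{-1}M^{1/2}.
\]
Cauchy's estimate gives $\|G^\zeta_{QQ}-G_{QQ}\|\le1/(2Y)$ for $|\zeta|\le c\la^2/(Y\log M)$. Since $T-T^\zeta=T(G^\zeta-G)T^\zeta$, we get $\|T^\zeta\|\le2Y$. Now use (\ref{res}).

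(b) Split $Z=\supp h$ into components by joining points at distance at most $\rho=CL\log(NMY)$. Write $T^{-1}=h^{-1}+G_{ZZ}=P+P'$, where $P$ is block diagonal. If $\varphi$ has Lipschitz constant $1/(N\rho)$, then $\|P'\|$ and $\|e^\varphi P'e^{-\varphi}\|$ are at most $1/(100Y)$, and $\varphi$ varies by at most one on each block. Hence $\|P^{-1}\|\le2Y$ and $\|e^\varphi Te^{-\varphi}\|\le CY$.

(c) Let $G^B$ be the given resolvents. Then
\[
(H_0+\sigma-E)\sum_B\chi_{3B}G^B\chi_B=1+\sum_B[H_0,\chi_{3B}]G^B\chi_B .
\]
The last sum is negligible, also after conjugation with $e^\varphi$ for $\varphi$ of Lipschitz constant $1/(2L)$. This gives the range. The comparison follows from the resolvent identity.
\end{proof}

\begin{lem}\label{reset}
Let a state satisfy (\ref{cons}), have range $(L_{n+1},M_{n+1})$, and have lags at most $\ell\le n^{-10}$. By changing $\sigma$ on $A$ one obtains a $(Cn^4\ell,Cn^4\ell)$-successor without lag. The numbers $\phi_x(A)$ grow by at most $Cn^4\ell$, and the range parameters by a factor $2^{Cn}$.
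\end{lem}
\begin{proof}
Let $h$ be supported in $A$ with $\|h\|_\infty=\la^2\rho$, $\rho\le c$. By (\ref{ward}) and (\ref{res}), $\|T\|\le2\la^2\rho$. By (\ref{rows}), entries on $A$ change by at most $C\rho$, and rows by $C\rho\la^{-1}$ in $\ell^2(O)$ and $C\rho\la^{-1/2}$ in $\ell^4(A)$. By Schur's test $K$ changes by $C\rho$. The identity $(1+Gh)[f,G']=[f,G](1-hG')$ shows that $D$ changes by a factor $1+O(\rho)$. Lemma \ref{range}(a) controls the range. It remains to remove the lag with $\rho\le Cn^4\ell$.

The map $h\mapsto(e_x)_{x\in A}$ is holomorphic and $O(\la^2)$ for $\|h\|_\infty\le c\la^2$. Its derivative at $0$ is $-(1-\tilde K)+\operatorname{diag}(2g_xe_x)$, where $\tilde K_{xy}=\beta_xG_{xy}^2$ for $x\ne y$ and $\tilde K_{xx}=0$. By (\ref{opt}), $\sum_y|\tilde K_{xy}|\gamma_y\le(1+C\ell)\gamma_x$. So $\|\tilde K^j\|_{\infty\to\infty}\le C$ for $j\le n^4$. Also $\|\tilde K\|\le2/3$, and the entries with $|x-y|>R_n$ contribute negligibly. For $j=n^4$ this gives
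\[
\|\tilde K^j\|_{\infty\to\infty}\le(3jR_n)^{d/2}(3/4)^j+o(1)\le1/2 .
\]
Thus the inverse of the derivative has norm at most $Cn^4$ on $\ell^\infty$. Cauchy's estimates and the contraction principle give the required zero.
\end{proof}

Applied to the free state, the lemma yields an $n_0$-regular state with $A=\Lambda$.

\section{Closing sites in a cube}\label{s4}

\subsection*{One site}
Close a site $z$ at which the state is tame. On $A\setminus z$ define the \emph{errors}
\[
(\cK_z)_{xy}=K'_{xy}-K_{xy}-\la^{-2}\beta_zK_{xz}K_{zy},\qquad\cE_z=D'-D_{A\setminus z}.
\]
Then $1-K'+\cK_z$ is the Schur complement of $1-K$, once the entry at $(z,z)$ has been changed to $\la^2/\beta_z=1+O(\la)$. We shall also change values at closed sites. For such a move the errors are $\cK=K'-K$ and $\cE=D'-D$. The errors of a move involve only sites that are still open. Hence after any sequence of moves
\begin{equation}\label{tele}
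D'=\Big(D+\sum\cE\Big)_{A'},\qquad\text{and (S3) holds with }\cK=\sum\cK,
\end{equation}
apart from the bound on $\|\cK\|$.

\begin{lem}\label{one}
Let a state be tame on $\cA$, with $\phi_x(\cA)\le2\ep\le1$ for $x\in\cA$, and close $z\in\cA$. The remaining entries on $\cA$ change by at most $C\ep^2$, and the $\phi_x$ grow by at most $C\ep^2$. Let $f,f'$ be supported in $\cA$, let $w$ be the restriction of $G_{\cdot z}$ to $\cA\setminus z$, and put $D^z(f)=\sum_{x\in O}|s_{xz}|^2(f_x-f_z)^2$. With all vectors restricted to $\cA\setminus z$,
\begin{gather}
\|\cK_zf\|_2\le C\ep\la\|wf\|_2,\qquad|\langle f',\EE_v\cK_zf\rangle|\le C\ell_z\la^2\|wf'\|_2\|wf\|_2,\label{Kz}\\
\la^{-2}W^{-1}(\cE_zf)\le C\ep^{4/3}D^z(f)+C\sum_{x\in\cA}|G_{xz}|^2|s_{xz}|^2(f_x-f_z)^2,\label{Ez}\\
|\EE_v\cE_z(f)|\le C\ell_zD^z(f).\label{Em}
\end{gather}
\end{lem}
\begin{proof}
We have $\|w\|_4\le2\ep\la^{-1/2}$, so the first claims follow from (\ref{close}). Next,
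\[
\cK_zf=-2\la^2t_z\,w\,G(wf)+\la^2(t_z^2-\beta_z)\,w^2\sum_yw_y^2f_y .
\]
H\"older's inequality, (\ref{ward}) and (\ref{rows}) give (\ref{Kz}).

On $O\setminus z$ put $u=\gamma^{1/2}G_{\cdot z}$ and $\tilde f=f-f_z$, so that $D^z(f)=\gamma_z\|\tilde fu\|_2^2$. Let $\bar f$ be the mean of $f$ with weights $|s_{xz}|^2$. Expanding $|s'_{xy}|^2$ gives
\[
\cE_z=\big(|t_z|^2\nu_z\gamma_z^{-2}-1\big)\Sigma-\re(t_z\Xi),
\]
where, with sums over $O\setminus z$,
\[
\Sigma(f)=\sum_x|s_{xz}|^2(f_x-\bar f)^2\le D^z(f),\qquad\Xi(f)=\sum_{x,y}\bar s_{xy}u_xu_y(f_x-f_y)^2 .
\]
The corresponding vectors are
\[
\Sigma f=\gamma_z|u|^2(f-\bar f),\qquad\Xi f=2u\tilde f\,(\bar su)-2u\,\bar s(\tilde fu).
\]
By the Ward identity, $(\bar su)_x=\gamma_x^{1/2}(\im G_{xz}-\bar G_{xz}\gamma_zg_z)$, so $|\bar su|\le C|u|$. Hence $|\Xi(f)|\le C\la^{-2}D^z(f)$, and (\ref{opt}) gives (\ref{Em}).

On $\cA$ we have $\|u\|_2\le C$, $\|u\|_4\le C\la^{1/2}\ep$ and $\|u\|_3\le C\ep^{2/3}$. Also $\|s\|_{\ell^2(O)\to\ell^4(\cA)}\le C\la^{1/2}$. By H\"older's inequality, each of the three vectors in $\cE_zf$ has $\ell^{6/5}$-norm at most $C\ep^{2/3}D^z(f)^{1/2}$. The vectors $\Sigma f$ and $t_zu\,\bar s(\tilde fu)$ have $\ell^2$-norm at most $C\la\ep D^z(f)^{1/2}$. The $\ell^2$-norm of $t_zu\tilde f(\bar su)$ produces the last sum in (\ref{Ez}). Now apply (\ref{sob}).
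\end{proof}

\subsection*{Spreading}
For a tame state let $F_{xy}=|s_{xy}|^2(\nu_x\nu_y)^{-1/2}$ for $x\ne y$ in $A$, and $F_{xx}=0$. Then $F_{xy}\asymp\la^2|G_{xy}|^2$, the row sums of $F$ are bounded, and
\[
X:=\nu^{1/2}D^{-1}\nu^{1/2}=\sum_{j\ge0}F^j .
\]
The next lemma says that the walk described by $F$ spreads quickly. Put $\kappa_n=2^{-n^{1/11}}$.

\begin{lem}\label{spread}
In an $n$-regular state, every $y\ge0$ on $A$ satisfies
\[
\langle y,Xy\rangle\le(1+\kappa_n^4)\|y\|_2^2+\kappa_n^4\la^2\ep_n^4\|y\|_1^2 .
\]
\end{lem}
\begin{proof}
We compare with an earlier state in the chain of successors. This is the free state if $n<n_0^{10}$, and otherwise the $l$-regular state with $l=\lfloor n^{1/10}\rfloor$. Let $\hat X,\hat F$ belong to it. By (S1), (S2) and (\ref{nu}), $\langle y,Xy\rangle\le(1+2^{-cn^{1/10}})\langle y,\hat Xy\rangle$. Since $\hat X=1+\hat F+\hat F\hat X\hat F$, the bound (\ref{cons}) gives
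\[
\langle y,\hat Xy\rangle\le\|y\|_2^2+C\langle y,\Gamma y\rangle,\qquad\Gamma=\hat F+\hat F^2+\la^4\hat F\cG\hat F .
\]
Let $\rho=2^{n/(4d+4)}$. By (\ref{reg}), the set $A$ is $\rho$-separated if $n>2n_0$. If $n\le2n_0$, a ball of radius $\rho$ contains at most $C\la^{-1}$ sites.

For the free state, $\Gamma_{xx'}\le C\la^2\langle x-x'\rangle^{-1}$. Indeed, in each product one of the steps has length at least $|x-x'|/3$, and we apply Lemma \ref{free}(a),(c). Hence
\[
\langle y,\Gamma y\rangle\le C\la\|y\|_2^2+C\la^2\rho^{-1}\|y\|_1^2 .
\]
For the $l$-regular state, $\|\hat F_{x\cdot}\|_2\le C\la\ep_l^2$, so $\Gamma_{xx}\le C\ep_l^{4/3}$ by (\ref{sob}). As $L_l\le2^{n^{3/10}}$, the range of this state gives $\Gamma_{xx'}\le C\la^2\rho^{-1}$ for $|x-x'|\ge\rho$. Hence
\[
\langle y,\Gamma y\rangle\le C\ep_l^{4/3}\|y\|_2^2+C\la^2\rho^{-1}\|y\|_1^2 .
\]
In both cases the claim follows, because $\ep_n^4\ge2^{-n/(5d+5)}$.
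\end{proof}

\subsection*{Many sites}
\begin{lem}\label{conc}
Let $(\xi_j)$ be a finite adapted sequence, and let $\EE_j$ be the conditional expectation before step $j$. Let $p\ge1$. The conclusions below hold outside an event of probability $Ce^{-p}$.
\begin{enumerate}
\item[(a)] Let the $\xi_j$ be matrices of size at most $e^p$, with $\|\xi_j\|\le\tau$ and
$\sum_j(\|\EE_j\xi_j^*\xi_j\|+\|\EE_j\xi_j\xi_j^*\|)\le\tau^2$.
Then all partial sums of $\xi_j-\EE_j\xi_j$ have norm at most $Cp\tau$.
\item[(b)] Let $\xi_j\in\ell^4$, with $\|\xi_j\|_4\le\tau$, $\sum_j\|\EE_j\xi_j\|_4\le\tau$, $\sum_j\|\EE_j|\xi_j|^2\|_2\le\tau^2$ and $\sum_j\EE_j\|\xi_j\|_4^4\le\tau^4$. Then all partial sums of $\xi_j$ have norm at most $Cp\tau$.
\end{enumerate}
\end{lem}
Part (a) is the matrix Freedman inequality \cite{Tr}. Part (b) is deduced from it in the appendix.

\begin{prp}\label{local}
Consider an $n$-regular state, a cube $B$ of side $R_n$, and $Q\subset\cA:=A\cap5B$. Assume that, for a fixed constant $\theta>0$,
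\begin{equation}\label{abs}
\la^2\sum_{y\in O\setminus Q}|G_{xy}|^2\ge\theta\qquad(x\in Q).
\end{equation}
Close the sites of $Q$ in uniformly random order, with independent values distributed as $\la\omega_0$. With probability at least $1-e^{-n^{100}}$ the following holds at all times.
\begin{enumerate}
\item[(a)] On the sites of $\cA$ which are still active, the entries of $G$ have changed by $\lesssim\ep_n^2$. The off-diagonal part of each row has changed by $\lesssim\kappa_n\ep_n\la^{-1/2}$ in $\ell^4$.
\item[(b)] The range is $(2^{Cn}L_n,2^{Cn}M_n)$.
\item[(c)] Summing over the closed sites $z\in Q\cap B$, we have $\|\sum\cK_z\|\le2^{-cn}$ on $\ell^2(\cA)$, and $|\sum\cE_z(f)|\le2^{-cn}D(f)$ for $f$ supported in $\cA$. Here $D$ is the initial form.
\end{enumerate}
\end{prp}
\begin{proof}
Write $\ep=\ep_n$. Let $Q_j$ and $\cA_j$ be the sites of $Q$ and $\cA$ still active after $j$ closures, and put
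\[
N_x=\la^2\sum_{y\in O\setminus Q}|G_{xy}|^2,\qquad S_x=\la^2\sum_{y\in Q}|G_{xy}|^2 .
\]
The second sum includes closed sites. We stop the process as soon as one of the following bounds fails:
\begin{itemize}
\item the entries on $\cA_j$ have changed by at most $\ep^{3/2}$, and $\phi_x(\cA_j)\le2\ep$ on $\cA_j$;
\item $S_x\le C_1$ on $Q_j$, and $\|G_{QQ}\|\le n^{C_2}\la^{-2}$;
\item the sum of all errors $\cE_z$ so far is bounded by $r_nD$ on functions supported in $\cA$.
\end{itemize}
Before stopping, the state is tame on $\cA_j$, the lags there are at most $C\ep^{3/2}$, and $D_j(f)\le2D(f)$ by (\ref{tele}). We show that with high probability better bounds hold up to and including the stopping step. The process then never stops.

A quantity attached to sites $x,y$ is frozen when one of them is chosen for closing. We have $\EE_j=|Q_j|^{-1}\sum_{z\in Q_j}\EE_v$ and $\sum_j|Q_j|^{-1}\le n^4$. So it suffices to bound sums over $z$ at a fixed time. We use Lemma \ref{conc} with $p=n^{101}$, and a union bound over $x,y\in\cA$.

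\emph{Step 1: absorption.} For $u=(u_x(j))$ define
\[
\cP[u]_x(j)=\sum_{i<j}|Q_i|^{-1}\sum_{z\in Q_i\setminus x}b_z|G_{xz}|^2u_z(i),
\]
with coefficients taken at time $i$. Let $\Theta=\la^2G\chi G^*$, where $\chi$ is the indicator of $O\setminus Q$ or of $Q$. Thus $\Theta_{xx}$ is $N_x$ or $S_x$. Its increment is
\[
-2\re(t_zG_{xz}\Theta_{zx})+|t_z|^2|G_{xz}|^2\Theta_{zz}.
\]
For $x,z\in Q_j$ we have $|\Theta_{zx}|\le C$ and $\sum_z|\Theta_{zx}|^2\lesssim\la^{-2}$. This follows from (\ref{ward}) and (\ref{rows}) in the first case, and from the stopping rule in the second. Therefore the squared increments sum to $\lesssim\ep^2$, and the means of the first term sum to $\lesssim\ep^{3/2}$. We obtain
\[
|\Theta_{xx}(j)-\Theta_{xx}(0)-\cP[\Theta_{\cdot\cdot}]_x(j)|\lesssim\ep\qquad(x\in Q_j).
\]
By (\ref{abs}), $N\ge\theta/2+\cP[N]$, while $N\le C$ by (\ref{rows}). Induction on $j$ now gives a comparison principle on $Q_j$:
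\begin{equation}\label{comp}
0\le u\le\eta+\cP[u]\quad\Longrightarrow\quad u\le2\eta N/\theta\le C\eta .
\end{equation}
In particular $S_x\le C_1/2$, if $C_1$ is a suitable constant.

\emph{Step 2: entries.} The squared increments of $G_{xy}$ sum to at most $C\la^2\sum_z|G_{xz}G_{zy}|^2\le C\ep^4$. So the martingale part is $\lesssim\ep^2$. Let $u_z=|g_z(j)-g_z(0)|$. From $e_z(0)=0$ and
\[
t_z(j)-t_z(0)=-(g_z(j)-g_z(0))\,t_z(j)\,t_z(0)
\]
we get $|e_z|\le b_zu_z(1+C\la u_z)$. Hence $u\le n^C\ep^2+\cP[u]$, and (\ref{comp}) gives $\ell_z\le Cu_z\lesssim\ep^2$ on $Q_j$. The drift of every entry is then $\lesssim\ep^2$ by (\ref{rows}).

\emph{Step 3: the norm.} The increment of $G_{QQ}$ is $\xi=-t_zww^T$ with $w=G_{Qz}$ and $\|w\|_2^2\le C_1\la^{-2}$. The Ward identity gives
\[
\sum_{z\in Q_j}ww^*\le C\la^{-2}\im G_{QQ}.
\]
Thus $\|\xi\|\le C\la^{-1}$, the variances sum to at most $C\la^{-2}\|G_{QQ}\|$, and the means sum to at most $C\ep^{3/2}\|G_{QQ}\|$. The variance is only linear in the norm, so
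\[
\|G_{QQ}\|\le\la^{-2}\big(n^{C+C_2/2}+n^{C+C_2}\ep^{3/2}\big),
\]
where $C$ does not depend on $C_2$. For large $C_2$ this improves the stopping bound. By (\ref{res}) we get $\|T\|\lesssim1$, and Lemma \ref{range}(a) gives (b).

\emph{Step 4: the errors.} By (\ref{Kz}) and (\ref{rows}), $\sum_z\|\cK_zf\|_2^2\le C\ep^2\|f\|_2^2$, and the means sum to $O(\ep^{3/2})$. For $\cE_z$ we use $\sum_zD^z(f)\le2D_j(f)\le4D(f)$, together with
\begin{equation}\label{heavy}
\sum_{x,z\in\cA_j}|G_{xz}|^2|s_{xz}|^2(f_x-f_z)^2\le2^{-cn}D(f).
\end{equation}
If $\ep\le\la$, this is clear from $|G_{xz}|^2\le4\ep$. If $\ep>\la$, then $\la\le2^{-a'n}$. By (\ref{cons}) and Lemma \ref{free}(a), $|G_{xz}|\le\la^c$ for $|x-z|>\la^{-1/d}$. The shorter pairs contribute at most $C\la^3W_A(f)\le C\la D(f)$, by (\ref{shift}). This proves (\ref{heavy}).

Now restrict $D$ to functions supported in $\cA$, so that $D^{-1}\le C\la^{-2}W^{-1}$. By (\ref{Ez}) and (\ref{Em}), the matrices $\xi=D^{-1/2}\cE_zD^{-1/2}$ satisfy $\sum_z\xi^2\le2^{-cn}$ for all choices of values, and their means sum to $O(\ep^{3/2})$. Lemma \ref{conc}(a) gives (c), and the same bound for the sum over all closed sites. The exponent $c$ does not depend on $a''$. So for small $a''$ the stopping bound is improved.

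\emph{Step 5: rows.} The increment of row $x$ is $\xi_y=-t_zG_{xz}G_{zy}$, $y\in\cA_j\setminus\{x,z\}$. We have $\|\xi\|_4\le C\ep^2$ and $\sum_z\|\xi\|_4^4\le C\ep^8$. By (\ref{rows}), $\|\sum_z\EE_v\xi\|_4\le C\ep^{3/2}\la^{-1/2}$. Let $F$ be the current matrix, restricted to $\cA_j$, and let $y=F_{x\cdot}$. Then $\sum_z\EE_v|\xi|^2\le C\la^{-2}Fy$, with $\|y\|_1\le C$ and $\|y\|_2^2\le C\la^2\ep^4$. All entries are nonnegative, so
\[
\|Fy\|_2^2\le\big\langle y,((1-F)^{-1}-1)y\big\rangle .
\]
By (\ref{tele}) and the stopping rule, $\langle y,(1-F)^{-1}y\rangle\le(1+2^{-cn})\langle y,Xy\rangle$, where $X$ belongs to the initial state. Lemma \ref{spread} gives $\|Fy\|_2\le C\kappa_n^2\la\ep^2$. So Lemma \ref{conc}(b) applies with $\tau\lesssim\kappa_n\ep\la^{-1/2}$. This proves (a) and improves the last stopping bound.
\end{proof}

\section{Thinning the active set}\label{s5}

The following lemma is a version of Beck's approach to the local lemma \cite{Be}.

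\begin{lem}\label{repair}
Let finitely many independent variables and events be given. Suppose each event depends on at most $J$ variables, and each variable affects at most $J$ events. Suppose all events have probability less than $\pi^J$, where $J\pi<1$. Then one can inspect the variables in order, keeping or replacing each, so that in the end no event occurs. Given the past, each replacement has probability at most $J\pi$.
\end{lem}
\begin{proof}
We maintain the rule that an event, $j$ of whose variables have been fixed, has conditional probability less than $\pi^{J-j}$. By Markov's inequality the next variable breaks the rule with probability at most $J\pi<1$. If it does, replace it by a sample conditioned to obey the rule. In the end every conditional probability is less than one, hence zero.
\end{proof}

Tile $\ZZ^d$ by cubes $B$ of side $R_n$, one of them centred at $0$.

\begin{lem}\label{select}
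For an $n$-regular state there is $A'\subset A$, containing $0$ if $A$ does, such that (\ref{abs}) holds for $Q=A\setminus A'$ and, for $x\in A'$,
\[
\phi_x(A')^4\le\ep_n^4/3,\qquad\sum_{y\in A'\setminus x}|x-y|^{-d-1}\le C_02^{n_0-n}/3 .
\]
\end{lem}
\begin{proof}
For $x,y\in A$ with $0<|x-y|\le R_n/4$ put
\[
w_{xy}=\la^2\ep_n^{-4}|G_{xy}|^4+C_0^{-1}2^{n-n_0}|x-y|^{-d-1},
\]
and put $w_{xy}=0$ otherwise. The row sums of $w$ are at most $2$, and the omitted pairs would contribute $o(1)$. Let $\zeta_x\in\{0,1\}$ be independent with mean $1/16$, and set
\[
A'=\{x\in A:\zeta_x=1,\ (w\zeta)_x\le1/4\}.
\]
The two displayed bounds hold for every $\zeta$.

Fix $x\in A$. Let $p_y=\la^2|G_{xy}|^2$ for $y\in A$ with $0<|y-x|\le R_n/4$, and $p_y=0$ otherwise. Then
\[
\sum_{y\in A'}p_y\ge\sum_yp_y\zeta_y\big(1-4(w\zeta)_y\big),
\]
and the right side has mean at least $\frac1{32}\sum_yp_y$. Changing $\zeta_z$ changes it by at most $C(p+wp)_z$, a vector of $\ell^2$-norm at most $C\ep_n^2$. By McDiarmid's inequality \cite{Mc}, a deviation of fixed size has probability at most $\exp(-c\ep_n^{-4})$. If there is none, (\ref{nu}) gives (\ref{abs}) at $x$, since the sites of $\Lambda^c$ count in full.

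Group the $\zeta_x$ by cubes. If $0\in A$, condition the central group on $0\in A'$, an event of probability at least $1/32$. Now apply Lemma \ref{repair} to the events that a deviation occurs for some $x\in B$.
\end{proof}

We need to add up errors over many regions. A \emph{run} is a finite sequence of moves, starting from a state that satisfies (\ref{cons}).

\begin{lem}\label{glue}
Let the moves of a run be divided into groups. Group $i$ acts on a set $U_i$ in a cube $B_i$ of side between $R_n$ and $L_{n+4}$, and has at most $2|B_i|$ moves. Let each site lie in at most $N\le2^n$ of the cubes $7B_i$. Suppose that for each $i$ there is a reference run from the same state, containing the moves of the group, such that:
\begin{itemize}
\item before and after each of these moves, the two runs agree within distance $2R_n$ of $U_i$, and both have range $(L_{n+1},M_{n+1})$;
\item in the reference run, each site of the group is tame when it is closed;
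\item there the errors of the group sum to at most $r$ and $rD$, respectively, on functions supported in $5B_i$. Here $r\ge2^{-n}$.
\end{itemize}
Then the given run satisfies (S2) and (S3) with $CNr$ in place of $r$.
\end{lem}
\begin{proof}
By (\ref{tele}) we must bound the total errors. The error $\cE^i$ of a group has the form $\frac12\sum e^i_{xy}(f_x-f_y)^2$. In both runs, (\ref{res}) shows that $e^i_{xy}$ and $\cK^i_{xy}$ are bounded by
\[
M_{n+1}^C\exp\big(-(\dist(x,U_i)+\dist(y,U_i))/L_{n+1}\big).
\]
Within distance $R_n$ of $U_i$, the resolvents of the two runs differ negligibly, and so do these coefficients. We may therefore replace them by the reference coefficients, restricted to $3B_i\times3B_i$. Summed over $i$, the changes are bounded by a negligible multiple of $e^{-|x-y|/L_{n+5}}$. By Schur's test and (\ref{shift}) they contribute at most $r$ and $rD$. The claim for $\cK$ follows from the bound on the overlap.

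For $\cE$, extend $f$ so that $W(f)=W_A(f)$, and write $f=\alpha+w$ with $\|\alpha\|_2^2+\la^{-4}\|\nabla w\|_2^2\le2W(f)$. Let $\chi_i$ be a cutoff which equals one on $3B_i$, is supported in $5B_i$, and varies on the scale of $B_i$. Put $f^i=\chi_i(f-c_i)$, where $c_i$ is the mean of $w$ over $5B_i$ if $5B_i\subset\Lambda$, and $c_i=0$ otherwise. Then $f^i$ vanishes outside $\Lambda$. Poincar\'e's inequality gives
\[
W(f^i)\le C\|\alpha\|_{\ell^2(7B_i)}^2+C\la^{-4}\|\nabla w\|_{\ell^2(7B_i)}^2 .
\]
In the second case we use that $w=-\alpha$ on $7B_i\setminus\Lambda$, a fixed fraction of $7B_i$. The restricted form takes the same value on $f$ and $f^i$. Removing the restriction again costs a negligible multiple of $W(f^i)$. So its value is at most $Cr\la^2W(f^i)$. Summing over $i$ and using (\ref{cons}) completes the proof.
\end{proof}

\subsection*{The thinning step}
Start from an $n$-regular state in which the $\omega_x$, $x\in A$, have not been inspected. Choose $A'$ by Lemma \ref{select}. Give the sites of $Q=A\setminus A'$ independent uniform closing times, and group the pairs (time, $\omega_z$) by cubes.

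For each $B$ consider the run that closes only $Q\cap5B$. The event that it violates Proposition \ref{local} depends on $5^d$ groups. By Lemma \ref{repair} we can avoid all these events by replacing some groups. Given the past, each replacement has probability at most $e^{-n^{99}}$. Now close all of $Q$ with the resulting times and values. No $\omega_x$ with $x\in A'$ has been inspected. A closed site with $\sigma_x\ne\la\omega_x$ is called a \emph{defect}. New defects arise only in cubes where a replacement was made.

At every time, the full run agrees on $5B$ with the local run. By Lemma \ref{range}(c) it has range $(2^{Cn}L_n,2^{Cn}M_n)$, and it inherits Proposition \ref{local}(a) up to negligible errors. Apply Lemma \ref{glue} with $U_i=B_i=B$. We obtain an $(n^C\ep_n^2,2^{-cn})$-successor with
\begin{equation}\label{thin}
\phi_x(A')\le(3^{-1/4}+n^C\kappa_n)\ep_n\le0.8\,\ep_n,\qquad\ell_x\lesssim\ep_n^2\qquad(x\in A').
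\end{equation}
If $n+1$ lies in the same epoch as $n$, Lemma \ref{reset} turns it into an $(n+1)$-regular state, provided $a''$ is small. Otherwise we first carry out the corrections of the next section.

\section{Correction of defects}\label{s6}

Let $n=n_{k+1}-1$, and consider the state just obtained. Put
\[
\ep=\ep_n\le2^{-an/2},\qquad N=\lfloor2^{n^{4/5}}\rfloor,\qquad\delta_k=2^{-n_{k+1}^{15}},\qquad\bar R_k=L_{n+4}.
\]
The numbers $N$, $n$ and $\la^{-1}$ are all $\ep^{-o(1)}$. Call $x$ \emph{$k$-resonant} if the restriction of $H_\omega$ to $\{y:|y-x|\le\bar R_k\}$ has an eigenvalue within $\delta_k$ of $E$. Split the defects into \emph{clusters} by joining those at distance at most $L_{n+3}$.

\begin{lem}\label{heal}
Let $Z$ be a cluster with at most $N$ sites. There is a run which closes some active sites within distance $R_n$ of $Z$ with their true values, and then possibly restores the true values on $Z$. It inspects no other active site, and it has the following properties.
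\begin{enumerate}
\item[(a)] The entries on active sites change by at most $\ep^{1/40}$, and $\phi_x\le\ep^{1/40}$. The errors sum to at most $\ep^{1/40}$ and $\ep^{1/40}D$. The range is always $(2^{Cn}L_n,M_n^3)$.
\item[(b)] If the values on $Z$ are not restored, every site of $Z$ is $k$-resonant.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: a few closures are harmless.} Close at most $\ep^{-1/4}$ sites, with arbitrary values. By Lemma \ref{one} and induction, $\phi_x\le2\ep$ throughout. Each closure changes entries by $C\ep^2$. Its errors are at most $C\ep$ and $C\ep^{1/2}D$, since $|G_{xz}|^2\le4\ep$. For the set $Q$ of sites closed between any two times, $\|G_{QQ}\|\le C+2|Q|\ep\la^{-1/2}\le C$. So the matrix $T$ in (\ref{res}) has norm at most $C\la$, and the range is $(2^{Cn}L_n,2^{Cn}M_n)$.

\emph{Step 2: which sites to close.} Put $\eta=\delta_k^3$ and
\[
\Gamma=\eta+\im G_{ZZ}=\eta+G_{OZ}^*\gamma G_{OZ},\qquad V=\gamma^{1/2}G_{OZ}\Gamma^{-1/2},\qquad\pi_x=\|V_{x\cdot}\|_2^2 .
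\]
The matrix $\Gamma$ is real, $\|V\|\le1$ and $\sum_x\pi_x\le N$. In one \emph{round} we close all active sites with $\pi_x\ge\ep^{1/5}$. There are at most $N\ep^{-1/5}$ of them, and they lie within $R_n$ of $Z$ by the bound on the range. We perform at most $J=Nn^{23}$ rounds, so Step 1 applies. Let $\Gamma_j$ be the matrix after $j$ rounds. By (\ref{res}) and Step 1,
\begin{equation}\label{round}
\Gamma_j\le C\la^{-2}\Gamma_i\quad(i\le j),\qquad\gamma_x\|G_{xZ}\Gamma_j^{-1/2}\|_2^2\le4\ep^{1/5},
\end{equation}
where in the second bound $G$ is the resolvent after round $j+1$ and $x$ is still active.

We claim that $\Gamma_j\le CJ\la^{-2}\Gamma_{j+1}$ for some $j<J$, with $C$ as in (\ref{round}). Suppose not, and put $\Sigma_j=\Gamma_j+\dots+\Gamma_J$. Then $\Sigma_j\ge\Sigma_{j+1}$. By (\ref{round}), for each $j$ there is a vector on which $\Gamma_j\ge\Sigma_{j+1}$, that is, $\Sigma_j\ge2\Sigma_{j+1}$. Hence $\det\Sigma_j\ge2\det\Sigma_{j+1}$, and
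\[
2^J\le(\|\Sigma_0\|/\eta)^N\le2^{Nn^{22}},
\]
a contradiction. Stop after round $j+1$ for the first such $j$. Then (\ref{round}) gives $\pi_x\le\ep^{1/6}$ for all active $x$.

\emph{Step 3: restoring the values.} Let $h=(\la\omega-\sigma)\chi_Z$, and let $T$, $G'$ be as in (\ref{res}). We make this change if $\|T\|\le1/\eta$. As $h$ is real, $\im T=-T^*\Gamma^0T=-T\Gamma^0T^*$ with $\Gamma^0=\im G_{ZZ}$. It follows that
\[
\|(\Gamma^0)^{1/2}T(\Gamma^0)^{1/2}\|\le1,\qquad\|(\Gamma^0)^{1/2}T\|^2,\ \|T(\Gamma^0)^{1/2}\|^2\le1/\eta .
\]
Hence $s'-s=-VUV^T$, where $U=\Gamma^{1/2}T\Gamma^{1/2}$ has norm at most $4$. So each active row of $G$ changes by at most $C\la^{-2}\ep^{1/12}$ in $\ell^2(O)$. This controls the entries, the $\phi_x$ and, by Schur's test, $K$. Moreover, by (\ref{sob}),
\[
\|[f,s'-s]\|_{HS}^2\le C\sum_{x\in A}\pi_xf_x^2\le C\ep^{1/18}N^{2/3}\la^{-2}D(f).
\]
Together with Lemma \ref{range}(b) this proves (a).

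\emph{Step 4: resonance.} If $\|T\|>1/\eta$, then $\|G'_{ZZ}\|\ge1/\eta$ by (\ref{res}). So there is $f$ supported in $Z$ with $\|f\|_2\le\eta$ such that $\psi=G'f$ has norm one on $Z$. Since $\psi=G(f-h\psi)$, it is negligible at distance $R_n-1$ or more from $Z$. Its restriction $\psi'$ to the $R_n$-neighbourhood of $Z$ therefore satisfies
\[
\|(H_0+\sigma+h-E)\psi'\|_2\le2\eta\|\psi'\|_2 .
\]
Taking imaginary parts gives $\la\|\chi_O\psi'\|_2\le C\eta^{1/2}\|\psi'\|_2$. On the closed sites of this neighbourhood, $\sigma+h=\la\omega$. Hence $\|(H_\omega-E)\psi'\|_2\le C\eta^{1/2}\|\psi'\|_2\le\delta_k\|\psi'\|_2$, which gives (b).
\end{proof}

Determine these runs separately for all clusters with at most $N$ sites, and then perform them one after another. Each cube $5B$ meets the sites changed by at most one of them, so Lemma \ref{range}(c) applies. Each run acts in a cube of side $2NL_{n+3}$. Since the clusters are $L_{n+3}$-separated, Lemma \ref{glue} applies with overlap $(CN)^d$. Finally we apply Lemma \ref{reset}.

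All changes made in this section, and the final $\phi_x$, are at most $\ep^{1/50}\le\ep_{n+1}/2$. The range is $(L_{n+1},M_{n+1})$, because $M_{n+1}\ge M_n^4$ at the end of an epoch. So the result is an $(n+1)$-regular state.

\section{Sparsity of defects}\label{s7}

We have constructed an $n$-regular state for every $n\ge n_0$. All decisions depend only on auxiliary randomness and on coupling constants at sites that are closed by the end of the current step. So, given the past, the $\omega_x$ at active sites remain independent with distribution $\mu$, as the thinning step requires. It remains to show that the defects disappear.

Let $I_\la$ be the set of $E\in I$ such that
\begin{equation}\label{weg}
\PP\{0\text{ is $k$-resonant}\}\le2^{-n_{k+1}^{14}}\qquad\text{for all }k\ge0 .
\end{equation}
The integral of the left side over $E$ is at most $2\delta_k(3\bar R_k)^d$. Markov's inequality gives $|I\setminus I_\la|\le\la$. If $\mu$ is H\"older continuous of order $\alpha$, the Wegner estimate of \cite{CKM} bounds the left side by $C\bar R_k^{2d}(\delta_k/\la)^\alpha$ for every $E$. Then $I_\la=I$. From now on let $E\in I_\la$.

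\begin{lem}\label{sparse}
A given site is a defect after epoch $k$ with probability at most $e^{-n_k^{50}}$.
\end{lem}
\begin{proof}
Put $J_k=n_k^{51}$. If $x$ is a defect after epoch $k$, one of the following holds.
\begin{enumerate}
\item[(i)] During epoch $k$ a replacement was made in a cube within distance $\bar R_k$ of $x$.
\item[(ii)] The site $x$ is $k$-resonant.
\item[(iii)] We have $k\ge1$, and after epoch $k-1$ there were $J_k$ defects within distance $\bar R_k$ of $x$, at mutual distances greater than $10\bar R_{k-1}$.
\end{enumerate}
Indeed, suppose (i) and (iii) fail. Then before the correction there are at most $J_k(21\bar R_{k-1})^d\le N$ defects within $\bar R_k$ of $x$ (none if $k=0$). As $NL_{n+3}\le\bar R_k$, the cluster of $x$ has at most $N$ sites. Lemma \ref{heal}(b) gives (ii).

Iterating (iii) produces a finite tree whose leaves are events of type (i) or (ii). In type (i) we specify the step $n$ and the cube. The leaves concern pairwise disjoint cubes. By successive conditioning, the probability that all leaves of type (i) occur is at most the product of the numbers $e^{-n^{99}}$. The leaves of type (ii) are independent and obey (\ref{weg}). By the Cauchy--Schwarz inequality, the probability of the tree is at most the product of the square roots of all these bounds.

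Let $q_k$ be the supremum over $x$ of the sum of these products over all trees, and let $q_{-1}=0$. Then
\[
q_k\le(3\bar R_k)^d\sum_{n\ge n_k}e^{-n^{99}/2}+2^{-n_k^{56}/2}+\big((3\bar R_k)^dq_{k-1}\big)^{J_k}.
\]
We have $\log\bar R_k\le Cn_k^{12}=Cn_{k-1}^{48}$. Induction gives $(3\bar R_k)^dq_{k-1}\le e^{-1}$ and $q_k\le e^{-n_k^{50}}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tech}]
Thinning never closes the origin. The correction in epoch $k$ can close it only if a defect lies within distance $\bar R_k$. Such a defect either remained from epoch $k-1$ or comes from a replacement in epoch $k$. By Lemma \ref{sparse} and the bound on replacements, the origin stays active forever with probability at least $1-\la$.

Since $\Lambda$ is finite, (\ref{reg}) shows that for large $n$ at most one site is active. By Lemma \ref{sparse} and the Borel--Cantelli lemma, almost surely there are no defects after all sufficiently late epochs. So with probability at least $1-\la$ we reach a regular state with $A=\{0\}$ and $\sigma=\la\omega$ on $\Lambda\setminus\{0\}$. By (\ref{cons}) and Lemma \ref{free}(a), it satisfies $|g_0-m_0(E)|\le C\la^{a'}$. Closing the origin with its true value gives the operator $H^\Lambda$, and by (\ref{close}) changes $g_0$ by $O(\la)$.
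\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{free}]
Here $G^0=(H_0-z)^{-1}$, where $z=E-\sigma^0$ and $\im z=\gamma\asymp\la^2$. The range follows from the Combes--Thomas argument. The symbol of $G^0$ is $R(k)=(\epsilon(k)-z)^{-1}$, with $\epsilon(k)=-2\sum_j\cos k_j$.

(a) The kernel of $e^{-itH_0}$ has modulus $\prod_j|J_{x_j}(2t)|$. We use the standard Bessel bounds
\[
|J_l(2t)|\le\min\{1,\ t^{|l|}/|l|!,\ C|4t^2-l^2|^{-1/4}\}.
\]
In the time integral for $G^0_{0x}$, the part $t\le|x|/10$ is exponentially small. For the rest, keep three factors and apply H\"older's inequality. This gives $C\langle x\rangle^{-1/2}$.

For $x=0$ the integrand is $O(\langle t\rangle^{-3/2})$. So $m_0$ is bounded and H\"older continuous of order $1/2$ on the closed upper half plane. The density of states is a convolution of arcsine densities, hence positive inside the band. The formula $e_x=-\sigma^0-\la^2m_0(z)+O(\la^3)$ bounds the lag. Boundedness of the density of states gives $\|R\|_2^2\le C\gamma^{-1}$ and $\|\nabla R\|_2^2\le C\gamma^{-3}$. Thus $\sum_x|G^0_{0x}|^4\le C\rho^d+C\la^{-2}\rho^{-1}$ for $\rho\ge1$, and we take $\rho=\la^{-2/(d+1)}$.

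(b) The matrix $K$ is a compression of the convolution with symbol
\[
\hat K(p)=\la^2\int R(k)R(k+p)\,dk=-\la^2\int_0^\infty\!\!\int_0^\infty e^{iz(t+t')}\prod_jJ_0(2|t+t'e^{ip_j}|)\,dt\,dt',
\]
where $dk$ is normalized. We have $|t+t'e^{ip_j}|\ge\max\{|t-t'|,(t+t')|\cos(p_j/2)|\}$. Fix a small constant $\rho>0$. If $|\cos(p_j/2)|\ge\rho$ for some $j$, the product is at most $C\langle t-t'\rangle^{-1}\langle t+t'\rangle^{-1/2}$, so $|\hat K(p)|\le C\la\log\la^{-1}$. Otherwise $|\epsilon(k)+\epsilon(k+p)|\le C\rho$. Since $0\notin I$, this implies $|R(k)^{-1}+R(k+p)^{-1}|\ge c$, and so $|\hat K(p)|\le C\la^2\|R\|_1\le C\la$.

(c) The moment bound follows from those on $\|R\|_2$ and $\|\nabla R\|_2$. So does the upper bound on the symbol of $D$, which is
\[
\hat D(p)=\tfrac12\gamma^2\int|R(k+p)-R(k)|^2dk .
\]
For the lower bound let $h=\epsilon(\cdot+p)-\epsilon$. This is a linear combination of the $\sin k_j$ and $\cos k_j$, with coefficient vector of length $\asymp|p|$. On the shell $|\epsilon-\re z|\le\gamma$,
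\[
|R(k+p)-R(k)|\ge\frac{c\,|h(k)|}{\gamma(\gamma+|p|)}.
\]
No nonzero combination of this kind vanishes on $\{\epsilon=E,\ \prod_j\sin k_j\ne0\}$. Indeed, the reflections $k_j\mapsto-k_j$ eliminate the sines. The vector $(\cos k_j)_j$ ranges over an open part of a hyperplane which misses the origin, and this eliminates the cosines. By compactness and the coarea formula, the integral of $|h|^2$ over the shell is at least $c\gamma|p|^2$. Hence $\hat D(p)\ge c\gamma|p|^2/(\gamma+|p|)^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{conc}(b)]
Let $\tau=1$ and $y=C_3p$. Stop when the partial sum $Y$ first has $\|Y\|_4>y$. We have $\|Y+\xi\|_4^4\le\|Y\|_4^4+\zeta$, where
\[
\zeta=4\re\langle|Y|^2Y,\xi\rangle+C\langle|Y|^2,|\xi|^2\rangle+C\|\xi\|_4^4 .
\]
Before stopping, $|\zeta_j|\le Cy^3$ and $\sum_j|\EE_j\zeta_j|\le Cy^3$. The inequality
\[
|\langle|Y|^2Y,\xi\rangle|^2\le\|Y\|_4^4\,\langle|Y|^2,|\xi|^2\rangle
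\]
gives $\sum_j\EE_j\zeta_j^2\le Cy^6$. By part (a), outside an event of probability $Ce^{-p}$ we have $\|Y\|_4^4\le Cpy^3$ up to and including the stopping step. For large $C_3$ this is less than $y^4$, so the process does not stop.
\end{proof}

\end{document}
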